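\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Order by disorder near saturation]{Order by disorder in the spin-1/2 triangular antiferromagnet near saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ground state energy of the spin-$\frac12$ XXZ antiferromagnet on the triangular lattice to second order near the saturation field, and prove that quantum fluctuations select local coplanar order at the Heisenberg point. Umbrella order takes over below the anisotropy $\Delta_c=0.4507\ldots$, which is the root of an explicit quadratic equation.
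\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg antiferromagnet on the triangular lattice is the basic model of frustrated magnetism. In a magnetic field its classical ground states form a continuous family that is not generated by symmetries \cite{KM}. The family contains umbrella states, in which the spins lie on a cone around the field, as well as coplanar states. Chubukov and Golosov \cite{CG} predicted in 1991, by an expansion for large spin, that quantum fluctuations select the coplanar ones. This is an instance of order by disorder \cite{VBCC,Sh}. Near saturation the flipped spins can be viewed as a dilute Bose gas \cite{BB}, and Nikuni and Shiba \cite{NS} used this to extend the argument to spin $\frac12$. For the XXZ model, ladder summations predict that coplanar order survives down to a critical anisotropy \cite{YMD,SJC,MYD}, numerically about $0.45$ for spin $\frac12$. These arguments are not rigorous.

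Order by disorder has been proved for certain reflection positive models, with classical spins \cite{BCK} or with large spins at positive temperature \cite{BCS}. Here the spin is $\frac12$, and neither reflection positivity nor a Perron--Frobenius argument is available. For the continuum Bose gas in two dimensions, the leading term of the energy is due to Lieb and Yngvason \cite{LY2} and the next one to Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO}. In three dimensions, the leading term is known for unfrustrated lattice bosons \cite{MNW}, and the second order for mixtures with soft potentials \cite{O}. To our knowledge, not even the leading behavior of the magnetization curve near saturation has been proved for the triangular antiferromagnet.

The purpose of this paper is to prove the predicted selection near saturation. The competing orders have the same energy to leading order, and their difference is as small as the Bogoliubov correction. We therefore have to compute the energy to second order.

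Our starting point is Hainzl's version \cite{H} of the method of Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS}. One works grand canonically, limits the particle number by dividing the particles into groups \cite{LY,BSo}, and applies a rotation that is generated by a number conserving pair operator. Its kernel is determined by requiring that the pair creation term cancels, and the gap absorbs the errors. The scattering data are then an output of the calculation. This suits our problem, which has two scattering channels and no radial equation to start from. We only need the first order of the rotation. In the lower bound it enters through a completion of squares, as in \cite{FS,NNRT,Br}. The use of reflections follows \cite{HHNST}, and the trial state is a dressed quasi-free state, as in \cite{FGJMO}.

Let $\LL$ be the lattice generated by $\delta_1=(1,0)$ and $\delta_{2,3}=(-\frac12,\pm\frac{\sqrt3}2)$. On the torus $\LL/L\LL$ we consider spins $\frac12$ with the Hamiltonian
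$$
H=\sum_{\langle x,y\rangle}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\big)-h\sum_xS^3_x,\qquad \Delta\ge0,
$$
where the first sum runs over nearest neighbor bonds. The saturation field is $h_s=3\Delta+\frac32$, and we put $h=h_s-\mu$ with $\mu>0$.

We regard a down spin as a boson. The spin space is then the subspace of the bosonic Fock space with no doubly occupied site, which we call the hard-core subspace. On it, $S_x^+$ acts as the annihilation operator $a_x$. After subtracting the energy of the polarized state, $H$ becomes the restriction to this subspace of the quadratic form
$$
H_\mu=\K+\V-\mu\N,\qquad \K={\rm d}\Gamma(t),\qquad \V=\Delta\sum_{\langle x,y\rangle}n_xn_y .
$$
Here $\N=\sum_xn_x$ is the particle number, and $t$ is a sum over elementary triangles,
\begin{equation}\label{kin}
\langle\psi,t\psi\rangle=\frac14\sum_{\triangle}\Big|\sum_{x\in\triangle}\psi(x)\Big|^2 .
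\end{equation}
Its symbol $\eps(k)=\frac32+\sum_j\cos(k\cdot\delta_j)$ vanishes exactly at $\pm Q$, where $Q=(\frac{4\pi}3,0)$, and $\eps(\pm Q+p)=\frac38p^2+O(|p|^3)$. Note that $3Q$ belongs to the reciprocal lattice.

The scattering of two particles at the same minimum, and at opposite minima, will produce the constants
\begin{equation}\label{b}
b_1=\ln36-\frac{4\pi\Delta}{\sqrt3\,(1+2\Delta)},\qquad b_0=\ln9-\frac{\pi\Delta}{\sqrt3\,(2+\Delta)} .
\end{equation}
Throughout, $\kappa=2\sqrt3\,\pi$.

\section{Main results}

Let $e(\mu)=\lim_{L\to\infty}L^{-2}\inf{\rm spec}\,H_\mu$. The limit exists because the spin interaction is bounded and of finite range. Our first result is its expansion at the saturation field.

\begin{theorem}\label{energy}
For every $\Delta\ge0$, as $\mu\downarrow0$,
$$
e(\mu)=-\frac{\mu^2}{2\kappa}\Big(\ln\frac1\mu+\max\Big\{b_1,\frac{b_0+b_1}2\Big\}-\frac12+o(1)\Big).
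$$
\end{theorem}

\begin{remark}
One has $b_0>b_1$ if and only if $\Delta>\Delta_c$, where $\Delta_c=0.4507\ldots$ is the unique positive solution of
$$
\pi\Delta(7+2\Delta)=\sqrt3\,\ln4\;(1+2\Delta)(2+\Delta).
$$
This agrees with the numerical value in \cite{YMD,MYD}. For the Heisenberg model, $\Delta=1$, the maximum in Theorem \ref{energy} equals $\ln18-\frac{5\pi}{6\sqrt3}$.
\end{remark}

To interpret the two branches, put $\rho=\kappa^{-1}\mu\ln(1/\mu)$ and consider the spin patterns
$$
S_x^+\approx\sqrt\rho\,\big(\zeta_+e^{\ii Q\cdot x}+\zeta_-e^{-\ii Q\cdot x}\big),\qquad \zeta\in\C^2,\quad|\zeta|=1 .
$$
Such a pattern is coplanar if $|\zeta_+|=|\zeta_-|$, and an umbrella if $\zeta_+\zeta_-=0$. The maximum in Theorem \ref{energy} is the maximum over the unit sphere of
$$
b(\zeta)=b_1\big(|\zeta_+|^4+|\zeta_-|^4\big)+2b_0|\zeta_+\zeta_-|^2 .
$$
The set $\cM$ of maximizers consists of the coplanar patterns if $\Delta>\Delta_c$, and of the umbrellas if $\Delta<\Delta_c$.

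We measure $\zeta$ by block spins. Given $\lambda_0\ge1$, let $\ell$ be the power of two with
\begin{equation}\label{ell}
\lambda:=\mu\ell^2\in[\lambda_0,4\lambda_0).
\end{equation}
For convenience we let $L\to\infty$ through the numbers $3\cdot2^j$, and we tile the torus by equilateral triangles $T$ of side $\ell$. Let $w_T(x)$ be the fraction of the six elementary triangles at $x$ that lie in $T$, so that $|T|:=\sum_xw_T(x)=\ell^2/2$. Put
$$
m_{T,\pm}=\frac1{|T|}\sum_xw_T(x)e^{\mp\ii Q\cdot x}S_x^+ .
$$
We call a real polynomial $F$ in $\zeta,\bar\zeta$ \emph{admissible} if its degree is at most four and $F(e^{\ii\theta}\zeta)=F(\zeta)$. We write $\widehat F_T$ for the operator obtained by substituting $m_T/\sqrt\rho$ for $\zeta$, with all adjoints on the left. Normalized states $\Psi=\Psi_{\mu,L}$ are \emph{approximate ground states} if
$$
\limsup_{L\to\infty}L^{-2}\langle\Psi,H_\mu\Psi\rangle\le e(\mu)+o(\mu^2).
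$$
Any choice of exact ground states qualifies.

\begin{theorem}\label{order}
Let $\Psi$ be approximate ground states, and let $F$ be admissible with $F=F_0$ constant on $\cM$. Then
$$
\lim_{\lambda_0\to\infty}\limsup_{\mu\to0}\limsup_{L\to\infty}\Big|\frac{|T|}{L^2}\sum_T\langle\Psi,\widehat F_T\Psi\rangle-F_0\Big|=0 .
$$
\end{theorem}

For $\Delta>\Delta_c$, and in particular for the Heisenberg model, we may take $F=(|\zeta_+|^2-\frac12)^2+(|\zeta_-|^2-\frac12)^2$ and $F_0=0$. Thus the block spins are coplanar in mean square, which also excludes superpositions of umbrellas. For $\Delta<\Delta_c$ the choice $F=(|\zeta|^2-1)^2+|\zeta_+\zeta_-|^2$ shows that they are umbrellas.

The next statement involves no blocks. It concerns the magnetization and the chirality
$$
\mathcal X=\sum_x\sum_{j=1}^3\big(S^1_xS^2_{x+\delta_j}-S^2_xS^1_{x+\delta_j}\big),
$$
whose modulus in an umbrella pattern is $\frac{3\sqrt3}2\rho L^2$.

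\begin{corollary}\label{cor}
For approximate ground states, as first $L\to\infty$ and then $\mu\to0$,
$$
\frac12-\frac1{L^2}\sum_x\langle\Psi,S^3_x\Psi\rangle=\frac{\mu\ln(1/\mu)}{2\sqrt3\,\pi}\,(1+o(1)).
$$
If $\Delta>\Delta_c$, then moreover $L^{-2}\langle\Psi,\mathcal X\Psi\rangle=o(\rho)$.
\end{corollary}

\begin{remark}
Theorem \ref{order} describes the order up to arbitrarily large multiples of the healing length $\mu^{-1/2}$. We do not prove long-range order. Nor do we determine the relative phase of $\zeta_+$ and $\zeta_-$, which distinguishes the two coplanar phases of \cite{YMD} and is expected to be fixed by three-particle processes.
\end{remark}

Section \ref{strategy} contains the main steps and the proof of Theorem \ref{energy}. Theorem \ref{order} and Corollary \ref{cor} are derived in Section \ref{selection}. The last two sections supply the trial state and the two-body estimates.

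\section{Strategy and main steps of the proofs}\label{strategy}

Constants $C,c>0$ depend at most on $\Delta$, unless they carry an index. Momenta are taken modulo the reciprocal lattice, and $dk$ is the normalized measure on the Brillouin zone.

A pair of slow particles has total momentum close to $2\sigma Q$ for some $\sigma\in\{1,0,-1\}$. We set $b_{-1}=b_1$ and
\begin{gather*}
D_\sigma(k)=\eps(k)+\eps(2\sigma Q-k),\qquad d_\sigma=2-|\sigma|,\\
\beta_\sigma=-\frac{2\Delta}{3(d_\sigma^2+2\Delta)},\qquad R_\sigma(E)=\frac{d_\sigma}\kappa\Big(\ln\frac1E+b_\sigma\Big).
\end{gather*}
The function $D_\sigma$ has $d_\sigma$ zeros, near which it behaves like $\frac34p^2$, and $\int D_\sigma\,dk=3$. The number $\beta_\sigma$ accounts for the nearest neighbor repulsion. Dropping the index, it satisfies
\begin{equation}\label{beta}
2\beta+3\beta^2+\frac{3d^2}{2\Delta}\beta^2=\beta,\qquad\quad \beta+3\beta^2+\frac{6\Delta}{d^2}\Big(\beta+\frac13\Big)^2=0 .
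\end{equation}
If $\Delta=0$, then $\beta=0$, and all terms with a factor $1/\Delta$ are to be omitted. The constants \eqref{b} come from the following lemma, which is proved in Section \ref{twobody}.

\begin{lemma}\label{scat}
As $E\downarrow0$, we have $\int_{D_\sigma>E}D_\sigma^{-1}dk+\beta_\sigma=R_\sigma(E)+o(1)$.
\end{lemma}

We will also use the function $\cE_\lambda(\tau)=\frac12(\sqrt{\tau^2+2\lambda\tau}-\tau-\lambda)$, $\tau>0$. It is the ground state energy of $(\tau+\lambda)a^*a+\frac\lambda2(a^2+a^{*2})$. It increases from $-\lambda/2$ to $0$, and $\cE_\lambda'(\tau)\le\lambda^2/(4\tau^2)$. Integration gives, for $\tau_*\ge\lambda$,
\begin{equation}\label{bogint}
\begin{aligned}
\int_0^{\tau_*}\cE_\lambda\,d\tau&=-\frac{\lambda^2}4\Big(\ln\frac{2\tau_*}\lambda-\frac12\Big)+O\Big(\frac{\lambda^3}{\tau_*}\Big),\\
\int_0^\infty\sqrt\tau\,\cE_\lambda'\,d\tau&\le C\lambda^{3/2}.
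\end{aligned}
\end{equation}

\subsection{Localization}
Let $\Omega$ be a union of elementary triangles, and define $w_\Omega$ as for $T$. On $\mathfrak h_\Omega=L^2(\Omega,w_\Omega)$ we define $t_\Omega$ by keeping the terms $\triangle\subset\Omega$ in \eqref{kin}. Let $H_\Omega\ge0$ be the form ${\rm d}\Gamma(t_\Omega)$ plus the pair potential $\Delta\,1_{|x-y|=1}$, restricted to the hard-core subspace of the Fock space over $\mathfrak h_\Omega$.

Suppose that $\Omega$ is tiled by sets $\Omega_j$. Then $w_\Omega=\sum_jw_{\Omega_j}$, so restriction of functions is an isometry from $\mathfrak h_\Omega$ into $\bigoplus_j\mathfrak h_{\Omega_j}$. Its second quantization maps into the tensor product of the Fock spaces. It preserves the kinetic energy, the particle number and the hard-core condition. Since $\sum_jw_{\Omega_j}(x)w_{\Omega_j}(y)\le w_\Omega(x)w_\Omega(y)$, we obtain in this representation
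\begin{equation}\label{loc}
H_\Omega\ge\sum_jH_{\Omega_j}.
\end{equation}

The reason for using triangles is that $t_T$ can be diagonalized exactly. Let $T$ have the corners $0,\ell\delta_1,-\ell\delta_3$. The reflections in its sides generate $W\ltimes\ell\LL'$, where $W$ is the group of order six that permutes the $\delta_j$, and $\LL'=\{x\in\LL:e^{\ii Q\cdot x}=1\}$. This group leaves $e^{\ii Q\cdot x}$ invariant and maps $T$ onto every other tile. Even reflection identifies $\mathfrak h_T$ with the $W$-invariant functions on the torus $\LL/\ell\LL'$, which has $6|T|$ sites, and it identifies $t_T$ with $t$. Hence $t_T$ has the orthonormal eigenfunctions
$$
u_k(x)=\big(|T|\,|Wk|\big)^{-1/2}\sum_{k'\in Wk}e^{\ii k'\cdot x},
$$
with eigenvalues $\eps(k)$. They are indexed by the $W$-orbits of momenta of this torus, and $|u_k|^2\le6/|T|$. We write $a_k=a(u_k)$ and $a_x=\sum_ku_k(x)a_k$.

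We introduce parameters $\nu\ge1$, $K\ge\nu+1$ and $M\gg K$, to be chosen in this order, and put
$$
g=\frac{\kappa}{\ln\ell},\qquad t_*=\frac38M^2,\qquad R_\sigma=R_\sigma(2t_*/\ell^2).
$$
In this section $o(1)$ refers to $\ell\to\infty$ with $\nu,K,M$ fixed. Constants $C_*$ may depend on these parameters and on $F$, but not on $\ell$.

We call $k$ \emph{low} if it is within $M/\ell$ of $\pm Q$, and \emph{high} otherwise. Let $v_j$ be real orthonormal Neumann eigenfunctions of the unit triangle, for the normalized Lebesgue measure, with $v_0=1$. We denote their eigenvalues by $p_j^2$ and put $t_j=\frac38p_j^2$. The $v_j$ are also combinations of orbit sums of plane waves. Counting lattice points gives
\begin{equation}\label{weyl}
t_j\ge\tfrac23\pi^2>6\quad(j\ne0),\qquad \#\{j:t_j\le\tau\}=\tau/\kappa+O(1+\sqrt\tau).
\end{equation}
Since $W$ fixes $Q$, the low modes span the same space as the functions $|T|^{-1/2}e^{\pm\ii Q\cdot x}v_j(x/\ell)$ with $|p_j|\le M$. On this space $\ell^2t_T$ differs from ${\rm diag}(t_j)$ by at most $C_*/\ell$.

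Let $a_{j\pm}$ be the corresponding annihilation operators. Then $a_{0\pm}$ represents $|T|^{1/2}m_{T,\pm}$. We write $\N_<$ and $\N_>$ for the numbers of low and high particles, $\N_1$ for the number of low particles with $j\neq0$, and $\N_+=\N_1+\N_>$. Finally, let $\Pi_K$ project onto the $v_j$ with $|p_j|\le K$, and define operator valued functions on the unit triangle by
$$
c_\pm=\sum_{|p_j|\le M}v_j\,a_{j\pm},\qquad \pi_{\pm1}=\Pi_K(c_\pm^2),\qquad \pi_0=2\Pi_K(c_+c_-).
$$
Thus $\pi_\sigma$ annihilates a low pair whose total momentum is within $K/\ell$ of $2\sigma Q$.

\subsection{The pair kernel}
We look for a generator that turns such a pair into a pair $(k,k')$ with at least one high particle. Its kernel is a source $J$, located where the particles interact, divided by the kinetic energy.

Define $\iota:\mathfrak h_T\to\mathfrak h_T\otimes\mathfrak h_T$ by $\langle\iota\eta,\xi\rangle=\sum_xw_T(x)\overline{\eta(x)}\xi(x,x)$. For $f_\sigma$ in the range of $\Pi_K$ we set
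\begin{equation}\label{J}
\begin{aligned}
\eta_\sigma(x)&=e^{2\ii\sigma Q\cdot x}f_\sigma(x/\ell),\\
J&=\sum_\sigma\big(1+\beta_\sigma(t_T\otimes1+1\otimes t_T)\big)\iota\eta_\sigma .
\end{aligned}
\end{equation}
The function $J$ is symmetric and supported in $|x-y|\le1$. Its coefficients in the eigenbasis are
\begin{equation}\label{Jk}
\begin{aligned}
J(k,k')&=\sum_\sigma\big(1+\beta_\sigma(\eps(k)+\eps(k'))\big)A_\sigma(k,k'),\\
A_\sigma(k,k')&=\langle u_ku_{k'},\eta_\sigma\rangle .
\end{aligned}
\end{equation}
Note the selection rule: $A_\sigma(k,k')=0$ unless the orbit of $k'$ comes within $K/\ell$ of $2\sigma Q-k$.

Let $\tau_k=\eps(k)-(\nu+1)/\ell^2$ for high $k$, and $\tau_k=0$ for low $k$. A prime on a sum over $k,k'$ means that they are not both low. The next lemma is proved in Section \ref{twobody}.

\begin{lemma}\label{green}
If $M\ge CK$, then, uniformly in the $f_\sigma$,
$$
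\frac1\Delta\|1_{|x-y|=1}J\|^2+\sideset{}{'}\sum_{k,k'}\frac{|J(k,k')|^2}{\tau_k+\tau_{k'}}\le\sum_\sigma\Big(R_\sigma+\frac{CK}M+o(1)\Big)\|\eta_\sigma\|^2 .
$$
\end{lemma}

This is an inequality between quadratic forms, so it also holds for $f_\sigma$ with values in a Hilbert space. We use it to replace $H_T$ by an operator on the low modes,
$$
\cH=\sum_{j\neq0,\pm}(t_j-1)a_{j\pm}^*a_{j\pm}+\sum_\sigma\frac1{R_\sigma}\int\pi_\sigma^*\pi_\sigma .
$$

\begin{lemma}\label{renorm}
Given $\nu$ and $K$, there is $M$ such that for large $\ell$
$$
\ell^2H_T\ge\cH+\nu\N_>-2
$$
on hard-core states with $g\N\le\nu$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a normalized hard-core state with $n\le\nu/g$ particles, and put $\xi(x,y)=a_xa_y\Psi$. We use \eqref{J} with $f_\sigma=|T|^{-1}R_\sigma^{-1}\pi_\sigma\Psi$. This is a sum of terms $|T|^{-1}v_j\Theta_i$, where $i=(j,\sigma)$, $|p_j|\le K$, and $\Theta_i=R_\sigma^{-1}\int v_j\pi_\sigma\Psi$.

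The operator $\int v_j\pi_\sigma$ has the form $\sum Y_{\alpha\alpha'}a_\alpha a_{\alpha'}$, with a sum over low modes and $\|Y\|\le C_K$. For large $\ell$ there are fewer than $\nu/g$ low modes. By Cauchy--Schwarz the operator then has norm at most $C_K\nu/g$ on $\{g\N\le\nu\}$. It commutes with all $a_k$, and $R_\sigma^{-1}\le g$. Therefore
\begin{equation}\label{Theta}
\|\Theta_i\|\le C_{K,\nu},\qquad\|\N_+^{1/2}\Theta_i\|\le C_{K,\nu}\|\N_+^{1/2}\Psi\| .
\end{equation}
The cutoff $K$ on the total momentum is there to make these constants independent of $M$.

Since $\xi$ vanishes on the diagonal, the interaction energy satisfies
\begin{equation}\label{sq1}
\frac\Delta2\|1_{|x-y|=1}\xi\|^2\ge\re\langle J,\xi\rangle-\frac1{2\Delta}\|1_{|x-y|=1}J\|^2 .
\end{equation}
Unfolding to the torus and using the orthogonality of plane waves, we see that the pairs of low modes contribute
\begin{equation}\label{LL}
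\frac1{|T|}\sum_\sigma R_\sigma^{-1}\|\pi_\sigma\Psi\|^2+o(\ell^{-2})
\end{equation}
to $\langle J,\xi\rangle$. The error comes from the terms with $\beta_\sigma$ in \eqref{Jk}, where $\eps(k)+\eps(k')\le C_*\ell^{-2}$.

The other pairs are removed by the kernel $\varphi(k,k')=J(k,k')/(\tau_k+\tau_{k'})$. To first order, the rotation with this kernel replaces $a_k\Psi$ by $a_k\Psi+\sum_{k'}a_{k'}^*\varphi(k,k')$. We expand
$$
0\le\sum_{k\ \rm high}\tau_k\Big\|a_k\Psi+\sum_{k'}a_{k'}^*\varphi(k,k')\Big\|^2 .
$$
The symmetry of $\varphi$ and the commutation relations give
\begin{equation}\label{sq2}
\sum_k\tau_k\|a_k\Psi\|^2+\re\sideset{}{'}\sum_{k,k'}\langle J(k,k'),a_ka_{k'}\Psi\rangle\ge-\frac12\sideset{}{'}\sum_{k,k'}\frac{\|J(k,k')\|^2}{\tau_k+\tau_{k'}}-X,
\end{equation}
where
$$
X=\sum_{k\ \rm high}\tau_k\sum_{k',k''}\langle a_{k''}\varphi(k,k'),a_{k'}\varphi(k,k'')\rangle .
$$

To estimate $X$, write $\varphi=\sum_i\varphi_i\Theta_i$ with scalar kernels $\varphi_i$. By Cauchy--Schwarz,
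$$
|X|\le\sum_{i,i'}\sum_{k\ \rm high}\Big\|\sum_{k'}\tau_k^{1/2}\,\overline{\varphi_i(k,k')}\,a_{k'}\Theta_{i'}\Big\|^2 .
$$
The matrix $\tau_k^{1/2}\varphi_i(k,k')$ has at most $C_K$ nonzero entries in each row and column. They are bounded by $C_K\ell^{-2}\tau_k^{-1/2}$, so the matrix has norm at most $C_K/(\ell M)$. In the two columns $k'=\pm Q$, the selection rule forces a high $k$ to be close to $0$, where $\tau_k\ge4$. These columns have norm at most $C_K\ell^{-2}$. With \eqref{Theta} we obtain
$$
\ell^2|X|\le C_{K,\nu}\big(M^{-2}\langle\Psi,\N_+\Psi\rangle+n\ell^{-2}\big).
$$

Now combine \eqref{sq1}, \eqref{LL}, \eqref{sq2} and Lemma \ref{green}. We have $\ell^2=2|T|$ and $\|\eta_\sigma\|^2=|T|^{-1}R_\sigma^{-2}\|\pi_\sigma\Psi\|^2\le C_{K,\nu}\ell^{-2}$. Hence, in the state $\Psi$,
$$
\ell^2H_T\ge\cH+\N_1+(\nu+1)\N_>-C_{K,\nu}\big(M^{-1}+M^{-2}\N_+\big)-o(1).
$$
For large $M$ the gap absorbs the term with $\N_+$.
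\end{proof}

\subsection{The low modes}
Expanding $1/R_\sigma$, we find on $\{g\N_<\le\nu\}$
\begin{equation}\label{expand}
\sum_\sigma\frac1{R_\sigma}\int\pi_\sigma^*\pi_\sigma=\sum_\sigma\frac1{d_\sigma}\Big(\frac g2-\frac{g^2}{4\kappa}\big(b_\sigma-\ln(2t_*)\big)\Big)\int\pi_\sigma^*\pi_\sigma+o(1).
\end{equation}
With $c=(c_+,c_-)$, the term of order $g$ is the normal ordered form of $\frac g2\|\Pi_K(c\otimes c)\|^2$. It is invariant under $U(2)$. The term of order $g^2$ is bounded by $C_*$, and it alone distinguishes between the patterns.

\begin{lemma}\label{crude}
Given $\nu$, one can choose $K$ such that, for every $M$ and large $\ell$,
$$
\cH\ge\frac g2\N_<^2+\N_1-C_*\qquad\text{on }\{g\N_<\le\nu\}.
$$
\end{lemma}

\begin{proof}
We claim that for large $K$, every $\C^2$-valued function $u$ on the unit triangle with $\|u\|^2\le\nu$ satisfies
\begin{equation}\label{class}
\tfrac14\|\nabla u\|^2+\tfrac12\|\Pi_K(u\otimes u)\|^2\ge\tfrac12\|u\|^4 .
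\end{equation}
This is clear if $\|\nabla u\|^2\ge2\nu^2$. Otherwise put $u'=\Pi_{K/2}u$, so that $u'\otimes u'$ lies in the range of $\Pi_K$. The inequality $\|f\|_4^2\le C\|f\|\,\|f\|_{H^1}$ gives
$$
\|(1-\Pi_K)(u\otimes u)\|\le(\|u\|_4+\|u'\|_4)\|u-u'\|_4\le C_\nu K^{-1/2}\|\nabla u\| .
$$
Since $\|u\otimes u\|\ge\|u\|^2$, the claim follows. By \eqref{weyl}, the remaining kinetic energy $\frac18\|\nabla u\|^2$ is at least $2\|(1-\Pi_0)u\|^2$.

We pass to operators by the quantum de Finetti theorem \cite{CKMR}. It states that for a state of $n$ bosons in $d$ modes there is a probability measure on unit vectors $u$ with the following property. For each $k\le n$, the normalized $k$-particle density matrix is within $4kd/n$, in trace norm, of the average of $|u^{\otimes k}\rangle\langle u^{\otimes k}|$. We apply this with $k=1,2$ in each sector $\N_<=n$, and use \eqref{class} for $\sqrt{gn}\,u$. The resulting errors are at most $C_*(1+gn)$.
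\end{proof}

From now on $K$ and $M$ are the functions of $\nu$ provided by Lemmas \ref{crude} and \ref{renorm}. We next remove the restriction on the particle number.

\begin{lemma}\label{groups}
If $\ell$ is a large power of two, then $\ell^2H_T\ge g\N^2/112$ on hard-core states with $g\N\ge14$.
\end{lemma}

\begin{proof}
Take $\nu=16$. For $gn\le16$, Lemmas \ref{renorm} and \ref{crude} give $\ell^2H_T\ge\frac g2n^2-C$ in the $n$-particle sector. For $gn\in[7,16]$ this exceeds $n$, provided that $\ell\ge\ell_0$. If $gn>16$, we divide the particles into groups of such sizes and drop the repulsion between different groups. As $H_T\ge0$, we conclude that $\ell^2H_T\ge\N-7/g$ for all particle numbers and all $\ell\ge\ell_0$.

Now let $gn\ge14$, and choose $j$ with $4^j\le gn/14<4^{j+1}$. The hard core implies $n\le\ell^2$, so $2^{-j}\ell\ge\ell_0$ for large $\ell$. We tile $T$ by $4^j$ triangles and apply \eqref{loc} and the bound just proved. This yields $\ell^2H_T\ge4^j(n-7\cdot4^j/g)\ge4^jn/2\ge gn^2/112$.
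\end{proof}

The next lemma is the main estimate.

\begin{lemma}\label{box}
Fix $\lambda_0\ge1$ and an admissible $F$, and let $\ell$ be as in \eqref{ell}. For small $\mu$, on hard-core states,
$$
\ell^2H_T-\lambda\N-\frac{\lambda^2}{4\kappa}\widehat F_T\ge-\frac{\lambda^2}{4\kappa}\Big(\ln\frac1\mu-\frac12+\max_{|\zeta|=1}\big(b(\zeta)+F(\zeta)\big)+\frac C{\sqrt{\lambda_0}}\Big).
$$
\end{lemma}

\begin{proof}
Take $\nu=1000\lambda_0$. Since $\rho|T|=(1+o(1))\lambda/g$, we have $\pm\widehat F_T\le C_*(1+g^2\N^2)$. On $\{g\N>\nu\}$, Lemma \ref{groups} bounds the left side below by $g\N^2/250-C_*(1+g^2\N^2)$, which is positive for small $\mu$. By Lemma \ref{renorm}, and because $\nu\ge\lambda$, it remains to bound
$$
\mathcal G=\cH-\lambda\N_<-\frac{\lambda^2}{4\kappa}\widehat F_T\qquad\text{on }\{g\N_<\le\nu\}.
$$

There $\mathcal G$ has norm at most $C_*/g$, and it changes $\N_1$ by at most two. Let $\chi_1^2+\chi_2^2=1$ be smooth functions of $g^{3/4}\N_1$, with $\chi_1$ supported in $\N_1\le2g^{-3/4}$ and $\chi_2$ in $\N_1\ge g^{-3/4}$. The difference between $\mathcal G$ and $\sum_i\chi_i\mathcal G\chi_i$ is a sum of double commutators, of norm at most $C_*g^{1/2}$. On the support of $\chi_2$, Lemma \ref{crude} gives
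$$
\mathcal G\ge-\frac{\lambda^2}{2g}+g^{-3/4}-C_* .
$$
This is better than required, as $\frac{\lambda^2}{2g}=\frac{\lambda^2}{4\kappa}\ln\ell^2$ and $\ell^2=\lambda/\mu$.

On the support of $\chi_1$ we expand \eqref{expand} in the operators $a_j=(a_{j+},a_{j-})$ with $j\ne0$. In the term of order $g$, the linear part vanishes because $\int v_j=0$. The cubic and quartic parts are bounded by $C_*g^{1/8}(\N_1+1)$. In the term of order $g^2$, everything except the part containing only $a_0$ is bounded by $C_*g^{1/2}(\N_1+1)$. We pay for all errors of the form $o(1)\N_1$ by lowering $t_j-1$ to $t_j-2$.

What is left is a polynomial in $a_0,a_0^*$ whose coefficients are at most quadratic in the other modes. We drop the restriction on $\N_<$ and write this polynomial as an integral over the coherent states of $a_0$, as in \cite{LSY}. It is then bounded below by the infimum of its anti-normal ordered symbol. At $a_0=z/\sqrt g$, $z\in\C^2$, the symbol equals
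\begin{equation}\label{symbol}
\frac{(|z|^2-\lambda)^2-\lambda^2}{2g}+\mathcal Q(z)-\frac{b(z)-|z|^4\ln(2t_*)+\lambda^2F(z/\sqrt\lambda)}{4\kappa},
\end{equation}
up to errors $O(\lambda+|z|^2)$ and $o(1)(1+|z|^4+\N_1)$. Here
\begin{align*}
\mathcal Q(z)={}&\sum_{j\ne0}\Big((t_j-2-\lambda)|a_j|^2+\re\,(\bar z\cdot a_j)^2\Big)\\
&+\sum_{0<|p_j|\le K}\Big(|z|^2|a_j|^2+|\bar z\cdot a_j|^2\Big),
\end{align*}
where $|A|^2$ stands for $A^*A$.

If $\big||z|^2-\lambda\big|\ge g^{1/10}$, the square in \eqref{symbol} contributes at least $C_*^{-1}g^{-4/5}(1+|z|^4)$. All other terms except $-\lambda^2/(2g)$ are at least $-C_*g^{-3/4}(1+|z|^4)$. So this case is again better than required.

Otherwise we drop the square and replace $z$ by $\sqrt\lambda\,\zeta$ with $|\zeta|=1$, at the cost of $o(1)(\N_1+1)$. The components of $a_j$ orthogonal to $\zeta$ contribute nonnegative terms to $\mathcal Q$. The parallel component contributes at least $\cE_\lambda(t_j-2)$ if $|p_j|\le K$, and at least $\cE_\lambda(t_j-2-2\lambda)$ if $|p_j|>K$. Replacing the second expression by the first changes the sum by at most $C\lambda^3/K^2\le C\lambda$. Integration by parts with \eqref{weyl} and \eqref{bogint} now gives
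$$
\mathcal Q\ge-\frac{\lambda^2}{4\kappa}\Big(\ln\frac{2t_*}\lambda-\frac12\Big)-C\lambda^{3/2}.
$$
We insert this into \eqref{symbol}. The terms with $\ln(2t_*)$ cancel, and $\ln\ell^2-\ln\lambda=\ln(1/\mu)$.
\end{proof}

There are $2L^2/\ell^2$ tiles. Summing Lemma \ref{box} over them and using \eqref{loc}, we obtain for every normalized spin state
\begin{equation}\label{master}
\begin{aligned}
\frac{2\kappa}{\mu^2L^2}\langle H_\mu\rangle\ge{}&-\ln\frac1\mu+\frac12-\max_{|\zeta|=1}(b+F)\\
&+\frac{|T|}{L^2}\sum_T\langle\widehat F_T\rangle-\frac C{\sqrt{\lambda_0}} .
\end{aligned}
\end{equation}
Taking $F=0$, and letting $\lambda_0\to\infty$ after $\mu\to0$, proves the lower bound in Theorem \ref{energy}. The upper bound is the content of the next lemma, whose proof we defer to Section \ref{trial}.

\begin{lemma}\label{upper}
For every unit vector $\zeta\in\C^2$,
$$
e(\mu)\le-\frac{\mu^2}{2\kappa}\Big(\ln\frac1\mu+b(\zeta)-\frac12+o(1)\Big).
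$$
\end{lemma}

\section{Proof of the selection of order}\label{selection}

\begin{proof}[Proof of Theorem \ref{order}]
Apply \eqref{master} to $\theta F$, with $\theta$ real, and bound the left side by Theorem \ref{energy}. This gives
$$
\limsup_{\mu\to0}\limsup_{L\to\infty}\ \theta\,\frac{|T|}{L^2}\sum_T\langle\Psi,\widehat F_T\Psi\rangle\le\max_{|\zeta|=1}(b+\theta F)-\max_{|\zeta|=1}b+\frac C{\sqrt{\lambda_0}} .
$$
As $\theta\to0$, the maximizers of $b+\theta F$ approach $\cM$. Hence the difference of the maxima is $\theta F_0+o(\theta)$. We let $\lambda_0\to\infty$, divide by $|\theta|$, and let $\theta\to0$ from either side.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $H_{\mu'}=H_\mu-(\mu'-\mu)\N$. Theorem \ref{energy} at $\mu'=(1\pm\theta)\mu$, followed by $\theta\to0$, gives $\langle\N\rangle=\rho L^2(1+o(1))$. This is the first claim.

The operator $\mathcal X$ is the second quantization of the form $\sum_{x,j}{\rm Im}\,\overline{\psi(x)}\ps\!i(x+\delta_j)$. Assign half of each bond to each adjacent elementary triangle. This splits the form into a sum over tiles of uniformly bounded forms on $\mathfrak h_T$. On the span of $|T|^{-1/2}e^{\pm\ii Q\cdot x}$, each of them equals $-\frac{3\sqrt3}2{\rm diag}(1,-1)$, because $e^{2\ii Q\cdot x}$ sums to zero over an elementary triangle. By Cauchy--Schwarz,
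\begin{align*}
|\langle\mathcal X\rangle|\le{}& C|T|\,\Big|\sum_T\big\langle|m_{T,+}|^2-|m_{T,-}|^2\big\rangle\Big|\\
&+C\langle\N\rangle^{1/2}\Big(\langle\N\rangle-|T|\sum_T\big\langle|m_{T,+}|^2+|m_{T,-}|^2\big\rangle\Big)^{1/2}.
\end{align*}
For $\Delta>\Delta_c$, we apply Theorem \ref{order} with $F=|\zeta_+|^2-|\zeta_-|^2$ and with $F=|\zeta|^2$. It shows that the right side divided by $\rho L^2$ tends to zero. The left side does not depend on $\lambda_0$.
\end{proof}

\section{Proof of Lemma \ref{upper}}\label{trial}

In this section the parameters are chosen differently. Put $\cL=\ln(1/\mu)$, and let $\ell$ be the multiple of three closest to $\mu^{-1/2}\cL^2$. We work on the torus $\LL/\ell\LL$. A momentum is now called low if it is within $p_*=\mu^{1/2}\cL^{50}$ of $\pm Q$, and we put $E_*=\frac34p_*^2$. All errors in the total energy must be $o(\ell^2\mu^2)=o(\ell^{-2}\cL^8)$.

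\subsection{The quasi-free state}
Let $\phi(x)=\zeta_+e^{\ii Q\cdot x}+\zeta_-e^{-\ii Q\cdot x}$. For $|p|\le p_*$, the functions $\ell^{-1}\phi(x)e^{\ii p\cdot x}$ are orthonormal. The form $t$ is diagonal on them, with values $t_p(1+O(p_*))$, where $t_p=\frac38p^2$. Let $a_p$ be their annihilation operators and $c_x=\ell^{-1}\sum_pe^{\ii p\cdot x}a_p$. Define
$$
\Gamma=\frac{|\zeta_+|^4+|\zeta_-|^4}{R_1(E_*)}+\frac{4|\zeta_+\zeta_-|^2}{R_0(E_*)},\qquad \rho_0=\frac\mu\Gamma ,
$$
so that $\kappa/\Gamma=\ln(1/E_*)+b(\zeta)+o(1)$.

Let $\Phi$ be the coherent state with $a_0\Phi=\ell\sqrt{\rho_0}\,\Phi$, tensored with the ground state of
$$
\sum_{0<|p|\le p_*}\Big((t_p+\mu)a_p^*a_p+\frac\mu2(a_pa_{-p}+a_p^*a_{-p}^*)\Big).
$$
The expectations $\gamma_p=\langle a_p^*a_p\rangle$ and $\alpha_p=\langle a_pa_{-p}\rangle$ satisfy
$$
(t_p+\mu)\gamma_p+\mu\alpha_p=\cE_\mu(t_p),\qquad \sqrt{\gamma_p},\ |\alpha_p|\le\frac{\mu}{2t_p},\qquad \gamma_p\le C\sqrt{\mu/t_p}.
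$$
Hence $\gamma:=\ell^{-2}\sum_{p\ne0}\gamma_p=O(\mu)$ and $\alpha:=\ell^{-2}\sum_{p\ne0}\alpha_p=O(\mu\ln\cL)$.

The Bogoliubov transformation shows that $\|a_p^ia_{-p}^j\Phi\|\le C\sqrt{\gamma_p}(1+\sqrt{\gamma_p})^{i+j-1}$ for $p\ne0$ and $1\le i+j\le5$. Put $\cA=1+\ell\sqrt{\rho_0}+\sum_{p\ne0}\sqrt{\gamma_p}$, so that $\cA\le\cL^5$. Since $\Phi$ is a product over the pairs $\{p,-p\}$, we get for $r\le5$ and $p\ne0$
\begin{equation}\label{l1}
\sum_{q_1,\dots,q_r}\|a_{q_1}\cdots a_{q_r}\Phi\|\le C\cA^r,\qquad \sum_{q,q'}\|a_pa_qa_{q'}\Phi\|\le C\sqrt{\gamma_p}\,\cA^2 .
\end{equation}

\subsection{The generator}
Let $\Theta$ be a vector in the Fock space over the above modes. Write $a_x^2\Theta=\phi(x)^2c_x^2\Theta=\sum_Pe^{\ii P\cdot x}\eta_P$. Each $P$ that occurs is within $2p_*$ of exactly one of the points $2\sigma Q$, which determines $\sigma$. Put $D^P(k)=\eps(k)+\eps(P-k)$, and let $\sum^P_k$ denote $\ell^{-2}$ times the sum over those $k$ for which $k$ and $P-k$ are both high. We define
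\begin{gather*}
r_P=\sideset{}{^P}\sum_k\Big(\frac1{D^P(k)}+\beta_\sigma\Big),\\
\omega(x,y)=-\sum_P\frac{\eta_P}{r_P}\sideset{}{^P}\sum_k\Big(\frac1{D^P(k)}+\beta_\sigma\Big)e^{\ii k\cdot x+\ii(P-k)\cdot y},
\end{gather*}
and $B\Theta=\frac12\sum_{x,y}a_x^*a_y^*\,\omega(x,y)$. The operator $B$ turns two low particles into two high ones, and it commutes with the $a_p$. The normalization $r_P$ ensures that $\omega(x,x)=-a_x^2\Theta$.

Comparing sums with integrals and using Lemma \ref{scat}, we find
\begin{equation}\label{rP}
r_{2\sigma Q}=R_\sigma(E_*)+o(1),\qquad r_P=R_\sigma(E_*)+O(1).
\end{equation}
For the second estimate, note that $D^P\ge cp_*^2$ in the sum, and that $D^P-D_\sigma=O(p_*\sqrt{D_\sigma})$ where $D_\sigma\ge p_*^2$. Moreover $\sum^P_k(D^P)^{-2}\le Cp_*^{-2}$, so
\begin{equation}\label{Bnorm}
\|B\Theta\|\le C\vartheta\sum_{p,q}\|a_pa_q\Theta\|,\qquad\vartheta:=(p_*\ell)^{-1}\le C\cL^{-52}.
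\end{equation}
In particular $B\Phi$ is very small, and it suffices to use the rotation to first order. We set $\Psi=(1+B)\Phi$. From now on $\eta_P$ and $\omega$ refer to $\Theta=\Phi$, and $\xi(x,y)=a_xa_y\Phi$.

The kinetic energy preserves the number of high particles. Its expectation in $B\Phi$ is that of the high pair plus at most
$$
C\sum_pt_p\|Ba_p\Phi\|^2\le C\vartheta^2\cA^4\sum_pt_p\gamma_p=o(\ell^{-2}),
$$
by \eqref{Bnorm} and \eqref{l1}. Using $\int D_\sigma\,dk=3$ for the high pair, we obtain
\begin{equation}\label{Kup}
\begin{aligned}
\langle\Psi,\K\Psi\rangle={}&\sum_{p\ne0}t_p\gamma_p+o(\ell^{-2})\\
&+\frac{\ell^2}2\sum_P\frac{\|\eta_P\|^2}{r_P^2}\big(r_P+\beta_\sigma+3\beta_\sigma^2+o(1)\big).
\end{aligned}
\end{equation}

For the interaction, write $a_xa_y\Psi=\xi(x,y)+\omega(x,y)+s(x,y)$. The remainder $s$ consists of the terms in which at least one of the two annihilators removes a low particle from $B\Phi$. We expand each such annihilator as $\phi(x)\ell^{-1}\sum_pe^{\ii p\cdot x}a_p$ and commute it through $B$. If the other one removes a high particle, we sum over its position and use that $B$ creates only two high particles. We also use $\|\N^{1/2}B\Theta\|\le2\|B\Theta\|+\sum_q\|Ba_q\Theta\|$. Then \eqref{Bnorm} and \eqref{l1} give
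\begin{equation}\label{rem}
\Big(\sum_{|x-y|\le1}\|(\N+2)^{1/2}s(x,y)\|^2\Big)^{1/2}\le C\ell^{-1}\vartheta\cA^5\le C\ell^{-1}\cL^{-27}.
\end{equation}

It remains to compute $\xi+\omega$ on a bond $(x,x+\delta)$. Put $q_{\pm1}=e^{\pm\ii Q\cdot\delta}$ and $q_0=\cos(Q\cdot\delta)=-\frac12$, so that $|q_\sigma|=1/d_\sigma$. Replacing $c_{x+\delta}$ by $c_x$ in $\xi$ costs at most $Cp_*\ell^{-2}\cA^2$ in norm, which is negligible. Up to this error, $(\xi+\omega)(x,x+\delta)$ equals
$$
\sum_Pe^{\ii P\cdot x}\frac{\eta_P}{r_P}\sideset{}{^P}\sum_k\Big(\frac1{D^P(k)}+\beta_\sigma\Big)\Big(q_\sigma-\frac{e^{\ii k\cdot\delta}+e^{\ii(P-k)\cdot\delta}}2\Big).
$$
The last bracket is $O(\sqrt{D^P(k)})$. So the inner sum converges, uniformly in $P$, to the corresponding integral at $P=2\sigma Q$. That integral equals $q_\sigma(\beta_\sigma+\frac13)$. Indeed, averaging over rotations by $2\pi/3$ replaces the last bracket by $q_\sigma D_\sigma(k)/3$. Together with \eqref{rem} this gives
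$$
\langle\Psi,\V\Psi\rangle=\frac{\ell^2}2\sum_P\frac{\|\eta_P\|^2}{r_P^2}\Big(\frac{6\Delta}{d_\sigma^2}\Big(\beta_\sigma+\frac13\Big)^2+o(1)\Big)+o(\ell^{-2}).
$$
By the second identity in \eqref{beta}, the terms with $\beta_\sigma$ cancel against those in \eqref{Kup}.

By Wick's theorem, $\|c_x^2\Phi\|^2=(\rho_0+\alpha)^2+4\rho_0\gamma+2\gamma^2$. Only the last two terms, which are $O(\mu^2\cL)$, contribute to momenta $P\ne2\sigma Q$. Thus \eqref{rP} is accurate enough, and
\begin{align*}
\ell^{-2}\langle\Psi,H_\mu\Psi\rangle&=\ell^{-2}\sum_{p\ne0}(t_p-\mu)\gamma_p-\mu\rho_0\\
&\qquad+\frac\Gamma2\big((\rho_0+\alpha)^2+4\rho_0\gamma+2\gamma^2\big)+o(\mu^2)\\
&=-\frac{\mu^2}{2\Gamma}+\ell^{-2}\sum_{0<|p|\le p_*}\cE_\mu(t_p)+o(\mu^2).
\end{align*}
The number of $p$ with $t_p\le\tau$ is $2\ell^2\tau/\kappa+O(1+\ell\sqrt\tau)$. By \eqref{bogint}, the second term therefore equals $-\frac{\mu^2}{2\kappa}(\ln(E_*/\mu)-\frac12+o(1))$. Altogether,
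\begin{equation}\label{trialenergy}
\ell^{-2}\langle\Psi,H_\mu\Psi\rangle=-\frac{\mu^2}{2\kappa}\Big(\ln\frac1\mu+b(\zeta)-\frac12+o(1)\Big).
\end{equation}

\subsection{Return to spins}
Let $\Psi'$ be the projection of $\Psi$ onto the hard-core subspace. Since $a_x^2\Psi=s(x,x)$, \eqref{rem} implies
$$
\|\N^{1/2}(\Psi-\Psi')\|^2\le\sum_x\|(\N+2)^{1/2}a_x^2\Psi\|^2\le C\ell^{-2}\cL^{-54}.
$$
The projection does not increase $\V$. Also $0\le\K\le\frac92\N$, $\langle\Psi,\K\Psi\rangle\le C\ell^{-2}\cL^9$, and $\|\Psi'\|^2=1+O(\cL^{-80})$. So the normalized spin state $\Psi'/\|\Psi'\|$ satisfies \eqref{trialenergy} as an upper bound. It has $\langle\N\rangle\le C\ell^2\mu\cL$.

Finally we pass to infinite volume. Choose $0\le\chi\le1$ vanishing on two lattice lines that cut the torus into a rhombus. Let $\chi=1$ at distance more than $\mu^{-1/2}$ from these lines, and let $\chi$ change by at most $C\mu^{1/2}$ along a bond. At each site $x$, apply the amplitude damping channel that keeps a down spin with probability $\chi_x^2$. It multiplies $\langle S_x^-S_y^+\rangle$ by $\chi_x\chi_y$. For $x\ne y$, it multiplies $\langle n_xn_y\rangle$ by $\chi_x^2\chi_y^2\le\chi_x^2$. The spins on the two lines are now up, so independent copies of the state can be placed side by side.

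Before applying the channel we average the state over translations. Denote the mean of $\chi^2$ by $\overline{\chi^2}=1-O(\cL^{-2})$. The mean of $\chi_x\chi_{x+\delta}$ is $\overline{\chi^2}-O(\mu\cL^{-2})$. Hence
$$
\ell^2e(\mu)\le\overline{\chi^2}\,\langle H_\mu\rangle+C\mu\cL^{-2}\langle\N\rangle ,
$$
which proves Lemma \ref{upper}. \qed

\section{Proofs of Lemmas \ref{scat} and \ref{green}}\label{twobody}

\begin{proof}[Proof of Lemma \ref{scat}]
The set $\{D_\sigma\le E\}$ has measure $d_\sigma E/\kappa+O(E^{3/2})$. Therefore $\int_{D_\sigma>E}D_\sigma^{-1}dk=I_\sigma+o(1)$, where $I_\sigma=\int(D_\sigma+E)^{-1}dk$.

We have $D_0=2\eps$ and $D_{\pm1}(\pm Q+k)=\frac92-\eps(k)$. The function $2\eps(k)=|1+e^{\ii k\cdot\delta_1}+e^{-\ii k\cdot\delta_2}|^2$ has the distribution of $|r+e^{\ii\theta'}|^2$. Here $r=2\cos\theta$, the angle $\theta$ is uniform on $[0,\frac\pi2]$, and $\theta'$ is uniform on the circle. Integration over $\theta'$ gives
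\begin{align*}
I_0&=\frac2\pi\int_0^{\pi/2}\frac{d\theta}{\sqrt{((r-1)^2+E)((r+1)^2+E)}},\\
I_{\pm1}&=\frac4\pi\int_0^{\pi/2}\frac{d\theta}{\sqrt{(9+2E-(r+1)^2)(9+2E-(r-1)^2)}} .
\end{align*}
Put $u=E^{1/4}$. All evaluations below hold up to $o(1)$.

In the first integral we may set $E=0$ where $|r-1|>u$. A primitive of $(4\cos^2\theta-1)^{-1}$ is
$$
\frac1{2\sqrt3}\ln\Big|\frac{\sqrt3+\tan\theta}{\sqrt3-\tan\theta}\Big| ,
$$
so this region contributes $\frac4\kappa\ln\frac3{2u}$. In the remaining region we linearize at $\theta=\frac\pi3$ and obtain $\frac4\kappa\ln\frac{2u}{\sqrt E}$. Thus $I_0=\frac2\kappa\ln\frac9E+o(1)$.

In the second integral we set $E=0$ where $\theta>u$. The square root becomes $4\sin\theta\sqrt{3+\sin^2\theta}$, and this region contributes
$$
\frac2\kappa\,{\rm arsinh}\Big(\frac{\sqrt3}2\cot u\Big)=\frac2\kappa\ln\frac{\sqrt3}u+o(1).
$$
For $\theta<u$ we may replace the square root by $4\sqrt{3\theta^2+E}$, which gives $\frac2\kappa\ln\frac{2\sqrt3\,u}{\sqrt E}$. Thus $I_{\pm1}=\frac1\kappa\ln\frac{36}E+o(1)$. Adding $\beta_\sigma$ yields \eqref{b}.
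\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
We return to the notation of Section \ref{strategy} and put $Z=\sum_\sigma\|\eta_\sigma\|^2$. For neighboring sites in the interior of $T$,
$$
J(x,y)=\frac12\sum_\sigma\beta_\sigma\big(\eta_\sigma(x)+\eta_\sigma(y)\big),\qquad \frac12\big|1+e^{2\ii\sigma Q\cdot(x-y)}\big|=\frac{d_\sigma}2 .
$$
The $f_\sigma$ belong to a fixed finite-dimensional space of smooth functions. The boundary sites, the variation of $f_\sigma(x/\ell)$ along bonds, and the oscillating cross terms therefore contribute $o(1)Z$. Hence
\begin{equation}\label{nn}
\frac1\Delta\|1_{|x-y|=1}J\|^2=\sum_\sigma\frac{3d_\sigma^2}{2\Delta}\beta_\sigma^2\|\eta_\sigma\|^2+o(1)Z .
\end{equation}

For the second term, Parseval's identity gives
\begin{equation}\label{pars}
\sum_{k'}|A_\sigma(k,k')|^2=\|\bar u_k\eta_\sigma\|^2\le\frac6{|T|}\|\eta_\sigma\|^2 .
\end{equation}
Call $k$ \emph{generic} if its distance to $\{0,\pm Q\}$ exceeds $(M+K)/\ell$, and the distance of $k-sk$ to $\{0,\pm Q\}$ exceeds $2K/\ell$ for all $s\in W\setminus\{1\}$.

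Let $k$ be generic. By the selection rule, all its partners $k'$ are high, and the functions $A_\sigma(k,\cdot)$ have disjoint supports. The nonzero frequencies of $|u_k|^2$ do not occur in $|\eta_\sigma|^2$, so the middle term in \eqref{pars} equals $\|\eta_\sigma\|^2/|T|$. Since $|\nabla\eps|\le C\sqrt\eps$ and $\nu+1\le K$, both $\eps(k)+\eps(k')$ and $\tau_k+\tau_{k'}$ equal $D_\sigma(k)+O(K\ell^{-1}\sqrt{D_\sigma(k)})$ on the support of $A_\sigma(k,\cdot)$. Generic orbits have six elements, and the torus has $6|T|$ momenta. Thus the generic $k$ contribute at most
$$
\sum_\sigma\frac{\|\eta_\sigma\|^2}{6|T|}\sum_{k\ \rm generic}\Big(\frac{(1+\beta_\sigma D_\sigma(k))^2}{D_\sigma(k)}+\frac{CK}{\ell\,D_\sigma(k)^{3/2}}\Big),
$$
where the inner sum is over momenta rather than orbits. We compare it with an integral, at the cost of $C/M$, and apply Lemma \ref{scat}. The result is at most
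\begin{equation}\label{gen}
\sum_\sigma\Big(R_\sigma+\beta_\sigma+3\beta_\sigma^2+\frac{CK}M+o(1)\Big)\|\eta_\sigma\|^2 .
\end{equation}

For the other $k$ we use the inequality in \eqref{pars}. Let $p(k)$ be $\ell$ times the distance of $k$ to $\{\pm Q\}$. In the primed sum, $\tau_k+\tau_{k'}\ge c\,\ell^{-2}\max\{M,p(k)\}^2$. There are three cases.

First, suppose that $k$ is within $(M+K)/\ell$ of $0$, or that $p(k)\le M-K$. Then every pair in the primed sum contains a momentum close to $0$, and its denominator is at least $4$. These $O(M^2)$ momenta contribute $o(1)Z$.

Second, there are $O(KM)$ momenta with $|p(k)-M|\le K$. They contribute at most $CZK/M$.

Third, all remaining nongeneric momenta lie within $CK/\ell$ of a fixed finite union of line segments. At most $CKr$ of them have $p(k)\le r$, for $r\ge M$. The sum of $p(k)^{-2}$ over them is at most $CK/M$, so they also contribute at most $CZK/M$.

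Adding \eqref{nn} and \eqref{gen}, and using the first identity in \eqref{beta}, completes the proof.
\end{proof}

\end{document}
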